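\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Rem}[Th]{Remark}

\newcommand{\eps}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\nx}{\mathsf{n}}
\newcommand{\new}{\mathrm{new}}

\begin{document}

\title{Noise-Induced Chaos near an Attracting Heteroclinic Network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a smooth vector field with an attracting heteroclinic network, perturbed by white noise of amplitude $\eps$. We prove that the stochastic flow is chaotic near the network for all small $\eps$: its top Lyapunov exponent is positive and of order $1/\log\eps^{-1}$, with explicit constants. This holds for planar networks with nonresonant stability indices and, under a generic condition on the noise, for networks of dissipative saddles in every dimension.
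\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-term dynamics of a diffusion with small noise near a heteroclinic network, that is, a finite collection of saddles joined by orbits of the drift. The dynamics on the network itself has zero entropy. We show that arbitrarily weak white noise turns an attracting network into a chaotic attractor.

The Freidlin--Wentzell theory \cite{FW} assigns zero cost to motion along a network, so it says little about what happens there. A finer theory has been built on exit problems near unstable critical points. Typical exits were described in \cite{Kif81,Day95} and atypically long ones in \cite{Mik95,BC21}. Estimates of these two kinds underlie the description of typical itineraries in \cite{SH90,Bak11} and of polynomially rare transitions in planar networks in \cite{BCP25}.

All these results are about the law of a single trajectory. They leave open a basic question about the long-term dynamics. Do solutions driven by the same noise synchronize, or does an uncertainty in the initial condition grow exponentially?

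To make the question precise, let $X$ solve
\begin{equation}\label{eq:intro}
dX_t=b(X_t)dt+\eps\sigma(X_t)dW_t,
\end{equation}
and let $J_t$ be the derivative of $X_t$ with respect to $X_0$. We ask for the sign of the top Lyapunov exponent
\[
\chi_\eps=\lim_{t\to\infty}t^{-1}\log\|J_t\|.
\]
For the other simple attractors, weak noise favors synchronization. See \cite{FGS17} for stable equilibria and \cite{TT04} for a phase reduction argument for limit cycles.

Lower bounds on Lyapunov exponents are known to be difficult without uniform hyperbolicity. Positivity has been proved for drifts that are conservative, or become so as $\eps\to0$ \cite{BG02,BBP22,CE23}. It has also been proved for limit cycles whose shear is large enough for the given noise \cite{ELR19,CE23}, confirming predictions of \cite{LY08}. Near a homoclinic loop, periodic forcing produces strange attractors for a set of amplitudes of positive measure \cite{WO11}. Random forcing produces intersections of invariant manifolds and horseshoes \cite{FS93,LW11,Yag18}, but these do not determine the exponent of a typical trajectory. We are not aware of an earlier determination of the sign of $\chi_\eps$ for an attracting network.

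Our main result, Theorem~\ref{thm:main}, gives the sign and the size of $\chi_\eps$. Its simplest case is a network that carries the invariant measure, has all connections equivalent by symmetry, and has more contraction than expansion at each saddle. Then
\begin{equation}\label{eq:simple}
\chi_\eps=\frac{\lam\log(1+\omega^2/\lam^2)}{2\log\eps^{-1}}+O\Big(\frac1{\log^2\eps^{-1}}\Big),
\qquad \omega^2=\frac{\int_\R|\dot m|^2dt}{\int_\R|m|^2dt}.
\end{equation}
Here $\lam$ is the unstable eigenvalue, and $m(t)$ is the product of $\sigma$ with the bounded solution of the adjoint variational equation along a connection. So the exponent is positive for a fixed drift, with no large parameter and no condition on shear. In the plane we also treat saddles with weak contraction, which are responsible for the non-Markovian itineraries of \cite{Bak11}. As consequences, we obtain random SRB measures with positive entropy, and a change from chaos to a negative exponent when the connections are split by a large multiple of $\eps$.

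The proof is based on the following picture. During one passage near a saddle, tangent vectors are contracted and expanded by powers of $\eps$. These powers cancel, and the sign of $\chi_\eps$ is decided by what remains. A trajectory that travels along a connection with phase $\theta$ misses the next stable manifold by about $\eps\xi(\theta)$, where $\xi(\theta)=\int m(t+\theta)dW_t$ is the Melnikov process of \cite{FS93}. It then takes time about $-\tau\log|\eps\xi(\theta)|$, for a constant $\tau$, to forget this displacement. Up to a translation, the phase is therefore transformed by
\[
\theta\mapsto\theta+\tau\log|\xi(\theta)|,
\]
a random counterpart of the singular limit maps of \cite{WO11}. The derivative of this map is $(\xi+\tau\xi')/\xi$. Since $\xi$ is a stationary Gaussian process, $\xi(\theta)$ and $\xi'(\theta)$ are independent. Thus the numerator is a centered Gaussian variable with a larger variance than the denominator, and the expected logarithm of the derivative is positive.

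The main work is to justify this computation for the derivative of the actual flow, uniformly in the initial tangent vector. As in \cite{BXY17}, the noise keeps that vector away from the contracted directions. We do not need a linearizing conjugacy at the saddles.

Section~\ref{sec:setting} contains the setting and the results. In Section~\ref{sec:proof} we derive them from two lemmas, which are proved in Section~\ref{sec:approx} by chaining local estimates. The local estimates are proved in Section~\ref{sec:local}.

\section{Setting and main results}\label{sec:setting}

The state space is $\R^d$ or the torus $\T^d$, with $d\ge2$. We consider an It\^o equation slightly more general than \eqref{eq:intro}:
\begin{equation}\label{eq:SDE}
dX_t=b(X_t)dt+\eps\sum_{i=0}^n\sigma_i(X_t)dW^i_t,\qquad W^0_t=t.
\end{equation}
Here $(W^1,\dots,W^n)$ is a standard Wiener process. The vector fields are smooth, the $\sigma_i$ are bounded, and all derivatives of $b$ and $\sigma_i$ of positive order are bounded. The term $\eps\sigma_0$ allows the connections to split, and the main case is $\sigma_0=0$. We write $(S^t)$ for the flow of $b$, and $L=\log\eps^{-1}$.

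We first describe the network $\Gamma$.
\begin{itemize}
\item It consists of finitely many hyperbolic critical points, called saddles, and their unstable manifolds. These manifolds are one-dimensional, and each of their branches converges to one of the saddles. The branches are called connections. For each connection $e$ we fix a parametrization $\gamma_e(t)=S^t\gamma_e(0)$.
\item At a saddle $O$, let $\lam>0$ be the unstable eigenvalue, $\ell$ a corresponding left eigenvector, and $-\mu<0$ the largest real part of the other eigenvalues. The stability index of $O$ is $\rho=\mu/\lam$.
\item On the stable manifold $W^s(O)$ we define
\[
\psi(z)=\lim_{t\to\infty}e^{-\lam t}\ell\,DS^t(z),\qquad M_i(z)=\psi(z)\sigma_i(z).
\]
The covector $\psi(z)$ is smooth in $z$, and its kernel is $T_zW^s(O)$.
\item For a connection $e$ ending at $O$, we set
\[
\psi_e(t)=e^{-\lam t}\psi(\gamma_e(t)),\qquad m_i(t)=\psi_e(t)\sigma_i(\gamma_e(t)),\qquad m=(m_1,\dots,m_n).
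\]
These functions and their derivatives decay exponentially as $|t|\to\infty$.
\end{itemize}
The stated properties of $\psi$ and $\psi_e$ are checked in Section~\ref{sec:coord}.

A \emph{side} is a pair $(e,s)$ with $s\in\{+,-\}$. It represents displacements from $\gamma_e$ on which $\psi_e$ has sign $s$, so it selects a connection $e'$ leaving the terminal saddle of $e$. If $d=2$, orbits close to $\gamma_e$ on the side $s$ continue along $e'$ on a definite side $s'$. Hence $(e,s)$ generates a periodic sequence of sides, which runs around the boundary of a cell. Let $O_1,O_2,\dots$ be the successive terminal saddles, with parameters $\lam_j,\mu_j,\rho_j$, and let
\[
\alpha_1=1,\qquad\alpha_{j+1}=\alpha_j\rho_j.
\]
Up to the first term exceeding $1$, these are the scaling exponents of \cite{Bak11}.

We make two assumptions.
\begin{itemize}
\item[(A)] If $d=2$, then for every side $\alpha_j\to\infty$, and $\alpha_j\ne1$ for $j\ge2$. If $d\ge3$, then every saddle is dissipative, that is, $\rho>1$.
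\item[(B)] At every saddle, $\ell\sigma_i(O)\ne0$ for some $i\ge1$. If $d\ge3$, we also require the following for every connection $e$. If $\bar v_t=DS^t(\gamma_e(0))\bar v_0$ is tangent to the stable manifold of the terminal saddle, and $DM_i(\gamma_e(t))\bar v_t=0$ for all $t\in\R$ and $i\ge1$, then $\bar v_0=0$.
\end{itemize}

\begin{Rem}
The condition $\alpha_j\to\infty$ says that the product of the indices around each cell exceeds $1$, which is the classical criterion for attraction. The rest of (A) in the plane excludes finitely many equalities between indices.

The second part of (B) is open and dense in $\sigma$. Indeed, a small change of $\sigma_1$ near $d-1$ points $\gamma_e(t_j)$ makes the functionals $\bar v_0\mapsto DM_1(\gamma_e(t_j))\bar v_{t_j}$ linearly independent. The noise need not be elliptic.
\end{Rem}

Under (A), the set $\Gamma$ is asymptotically stable (Lemma~\ref{lem:first}). We fix any compact neighborhood $U$ of $\Gamma$ contained in its basin of attraction.

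Next we define the limiting quantities.
\begin{itemize}
\item For a side $(e,s)$, let $k$ be the least index with $\alpha_{k+1}>1$; if $d\ge3$, then $k=1$. The passage through $O_1,\dots,O_k$ is called the \emph{run} of $(e,s)$. Let $\nx(e,s)$ be the connection along which it leaves $O_k$, and let
\[
\tau(e,s)=\sum_{j=1}^k\alpha_j/\lam_j.
\]
\item With $\|\cdot\|$ denoting the norm of $L^2(\R;\R^n)$, we set
\[
\omega_e=\frac{\|\dot m\|}{\|m\|},\qquad a_e=\frac1{\|m\|}\int_\R m_0(t)dt.
\]
By (B), $m$ is not identically zero, so $0<\omega_e<\infty$.
\item Let $Z,Z'$ be independent standard Gaussian variables and $s=\sgn(Z+a_e)$. The rule $e\mapsto\nx(e,s)$ defines a Markov chain on the connections. Let
\[
R_e=\E\log\Big|1+\frac{\tau(e,s)\omega_eZ'}{Z+a_e}\Big|,\qquad D_e=\E\,\tau(e,s),\qquad
\Lambda(\pi)=\frac{\sum_e\pi_eR_e}{\sum_e\pi_eD_e}.
\]
\item Let $I=[\Lambda_-,\Lambda_+]$ be the set of values of $\Lambda(\pi)$ over the stationary distributions $\pi$ of this chain. It is a single point if the chain has one recurrent class.
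\end{itemize}

For an invariant probability measure $\nu$ of \eqref{eq:SDE}, let
\[
\chi(\nu)=\lim_{t\to\infty}\frac1t\int\E_z\log\|J_t\|\,\nu(dz).
\]
If $\nu$ is ergodic, this is the almost sure top Lyapunov exponent.

\begin{Th}\label{thm:main}
Assume {\rm(A)} and {\rm(B)}. There are $C,c>0$ such that the following holds for all small $\eps$.
\begin{enumerate}
\item For all $z\in U$, all unit vectors $v$, and all $t\in[L^4,\exp(c\eps^{-2})]$,
\begin{equation}\label{eq:main}
\E_z\dist\Big(\frac Lt\log|J_tv|,\ I\Big)\le\frac CL.
\end{equation}
\item For every invariant probability measure $\nu$,
\[
\dist\big(L\chi(\nu),I\big)\le C\big(L^{-1}+L\,\nu(U^c)\big).
\]
\item If $\sigma_0=0$, then
\begin{equation}\label{eq:Lambda}
\Lambda(\pi)=\frac{\sum_{e,s}\pi_e\log\big(1+\omega_e^2\,\tau(e,s)^2\big)}{2\sum_{e,s}\pi_e\,\tau(e,s)}.
\end{equation}
In particular, $\Lambda_->0$.
\end{enumerate}
\end{Th}

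Part (1) requires nothing of the dynamics away from $\Gamma$. When there is no competing attractor, part (2) takes the following form.

\begin{Cor}\label{cor:SRB}
In the setting of Theorem~\ref{thm:main}, suppose that the state space is $\T^d$, that $\sigma_1,\dots,\sigma_n$ span $\R^d$ at every point, and that the basin of $\Gamma$ is dense. Then the top Lyapunov exponent $\chi_\eps$ of the unique invariant measure satisfies
\[
\frac{\Lambda_-}L-\frac C{L^2}\le\chi_\eps\le\frac{\Lambda_+}L+\frac C{L^2}.
\]
If $\sigma_0=0$, then for all small $\eps$ the stochastic flow has positive entropy, and its sample measures have absolutely continuous conditional measures on unstable manifolds. In particular, the sample measures have no atoms, and there is no synchronization.
\end{Cor}

The chaos persists if the connections are split by a small multiple of $\eps$, and disappears for a large multiple.

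\begin{Cor}\label{cor:split}
In the setting of Corollary~\ref{cor:SRB}, let $\sigma_0=\varkappa\tilde b$, where $\varkappa\in\R$ and $\int\psi_e(t)\tilde b(\gamma_e(t))dt\ne0$ for every $e$. There are $\varkappa_1,\varkappa_2>0$ such that
\[
\liminf_{\eps\to0}L\chi_\eps>0\quad\text{if }|\varkappa|<\varkappa_1,\qquad
\limsup_{\eps\to0}L\chi_\eps<0\quad\text{if }|\varkappa|>\varkappa_2.
\]
\end{Cor}

\begin{Rem}
In the first two items the noise is $\eps\,dW$, with $n=d$ and $\sigma_0=0$.
\begin{enumerate}
\item For $\delta\in(0,1)$, consider the dissipative cellular flow on $\T^2$,
\[
b(z)=\big(\sin z_1(\cos z_2-\delta\cos z_1),\ -\sin z_2(\cos z_1+\delta\cos z_2)\big).
\]
The function $H=\sin z_1\sin z_2$ satisfies $b\cdot\nabla H=-\delta H(\cos^2z_1+\cos^2z_2)$. Hence $\Gamma=\{H=0\}$ attracts everything except four repelling equilibria. Here $\lam=1-\delta$ and $\mu=1+\delta$, and all connections are equivalent, so Corollary~\ref{cor:SRB} gives \eqref{eq:simple}.

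\item The Guckenheimer--Holmes network \cite{GH88} in $\R^3$ is generated by $b_1=z_1(1-z_1^2-pz_2^2-qz_3^2)$ and its cyclic permutations, modified outside a large ball. Let $0<q<1$ and $p+q>2$. The eigenvalues at the saddles are $1-q$, $1-p$ and $-2$, so (A) holds.

To check (B), take a connection in $\{z_3=0\}$. There $\psi=(0,0,e^\phi)$, where $b\cdot\nabla\phi=h-q$ and $h=pz_1^2+qz_2^2$. If $D\phi\,\bar v_t\equiv0$, then differentiating in $t$ gives $Dh\,\bar v_t\equiv0$ and $D(b\cdot\nabla h)\bar v_t\equiv0$. In the variables $(z_1^2,z_2^2)$, the Jacobian of $(h,b\cdot\nabla h)$ at the initial saddle is $-2p(p^2-1+(1-q)^2)\ne0$. Hence $\bar v=0$, and Theorem~\ref{thm:main} applies.

\item We do not treat saddles with several unstable directions. Also, when $\Lambda_-<\Lambda_+$, we do not locate $L\chi_\eps$ within $I$. That would require rates of rare transitions of the kind computed in \cite{BCP25}.
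\end{enumerate}
\end{Rem}

\section{Proof of main results}\label{sec:proof}

We fix a small $\beta>0$ and set $r=\eps^\beta$. Constants $C,c>0$ may change from line to line, and do not depend on $\eps$ or on the initial data. They may depend on $\beta$, except for the constant $C$ in an exponent $C\beta$. Finitely many inequalities of the form $C\beta<\mathrm{const}$ will be used, and $\beta$ is chosen to satisfy them. Powers of $L$ are absorbed into $\eps^c$ and $\eps^{-C\beta}$ without comment. An event holds \emph{with high probability} (w.h.p.) if its probability is at least $1-CL^{-5}$.

If $d\ge3$, we decrease $\mu$ slightly at each saddle, keeping $\rho>1$. This does not change $I$. In Section~\ref{sec:coord} we construct smooth coordinates $(x,y)\in\R\times\R^{d-1}$ near each saddle such that
\begin{equation}\label{eq:chart}
b=\big(g(x,y)x,\ A(x,y)y\big),\qquad g(0,y)=\lam,\qquad\langle y,A_0y\rangle\le-\mu|y|^2,
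\end{equation}
where $A_0=A(0,0)$, and such that $\psi=Dx$ on $\{x=0\}$. If $d=2$, then $A_0=-\mu$. Tangent vectors are written as $v=(u,w)$ in these coordinates.

A \emph{departure point} is a point $z=(x,y)$ with $r/2\le|x|\le2r$ and $|y|\le r$. We have $(x,0)=\gamma_e(t_-)$ for some connection $e$, and we say that $z$ is on $e$. In terms of the eigenvalue of the saddle near $z$,
\begin{equation}\label{eq:tminus}
t_-=t_-(z)=\lam^{-1}\log r+O(1).
\end{equation}
A vector at $z$ decomposes as
\begin{equation}\label{eq:phase}
v=\theta\,b(z)+(0,w'),\qquad\theta=\theta(v)=\frac u{gx},\qquad w'=w-\theta Ay.
\end{equation}
We call $\theta(v)$ the \emph{phase} of $v$. The point $z$ is \emph{fresh} if $|y|\le\eps L^2$. A nonzero vector at a fresh point is \emph{aligned} if $|w|\le\eps L^2|\theta(v)|$. In that case $|v|\asymp r|\theta(v)|$.

The theorem follows from two lemmas. The first brings the process to a fresh point, and the second describes one run.

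\begin{Lemma}\label{lem:entrance}
If $X_0\in U$, then w.h.p.\ $X$ visits a fresh point before time $CL^2$.
\end{Lemma}

\begin{Lemma}\label{lem:run}
Let $X_0$ be a fresh point on $e$, and let $v\ne0$. There are a stopping time $\varsigma\in[\beta L,CL]$ and a standard Gaussian vector $(Z,Z')$, determined by the noise up to time $\varsigma$, such that the following holds w.h.p., with $s=\sgn(Z+a_e)$:
\begin{enumerate}
\item $X_\varsigma$ is a fresh point on $\nx(e,s)$, and $J_\varsigma v$ is aligned;
\item $\varsigma=\tau(e,s)\big(L-\log|Z+a_e|\big)+t_-(X_\varsigma)-t_-(X_0)+O(1)$;
\item if $v$ is aligned, then
\[
\theta(J_\varsigma v)=\theta(v)\Big(1+\frac{\tau(e,s)\omega_eZ'}{Z+a_e}\Big)\big(1+O(\eps^c)\big).
\]
\end{enumerate}
\end{Lemma}

These lemmas are proved in Section~\ref{sec:approx}. We also need two standard bounds. By It\^o's formula,
\begin{equation}\label{eq:crude}
d\log|J_tv|=O(1)dt+\eps\,d\mathcal N_t,
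\end{equation}
where $\mathcal N$ is a martingale with $d\langle\mathcal N\rangle_t\le Cdt$. Next, there is $t_0$ such that the sets $S^tU$, $t\ge t_0$, lie in one compact subset of the interior of $U$. We apply Gronwall's inequality and the exponential martingale inequality on consecutive intervals with lengths in $[t_0,2t_0]$. This gives $c_U>0$ such that
\begin{equation}\label{eq:stay}
\Pp_z\{X_t\notin U\}\le Ct\exp(-c_U\eps^{-2}),\qquad z\in U,\quad t\ge t_0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Part (1).} First let $t=T\in[L^4,2L^4]$. We apply Lemma~\ref{lem:entrance}, and then Lemma~\ref{lem:run} once to align the vector. After that we apply Lemma~\ref{lem:run} another $K=\lceil2L^3/\beta\rceil$ times, using the strong Markov property of $(X_t,J_tv)$. The event $\mathcal G$ that all these applications succeed has probability at least $1-CL^{-2}$.

Let $(Z_j,Z'_j)$, $1\le j\le K$, be the Gaussian vectors of the last $K$ runs, and let $e_1$ be the connection on which the first of them starts. After a failure, we complete these definitions with independent Gaussian vectors and, if necessary, an arbitrary $e_1$. The vectors are then i.i.d.\ and independent of $e_1$. With $s_j=\sgn(Z_j+a_{e_j})$, set
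\[
e_{j+1}=\nx(e_j,s_j),\qquad\mathsf d_j=\tau(e_j,s_j),\qquad
\mathsf r_j=\log\Big|1+\frac{\mathsf d_j\omega_{e_j}Z'_j}{Z_j+a_{e_j}}\Big|.
\]
Then $(e_j)$ is the Markov chain of Section~\ref{sec:setting}.

Let $K'\le K$ be the number of these runs completed by time $T$. On $\mathcal G$, they cover $[0,T]$ except for an initial interval of length $O(L^2)$ and a final one of length $O(L)$. By Lemma~\ref{lem:run} and \eqref{eq:crude}, on $\mathcal G$ we have
\begin{align*}
\log|J_Tv|&=\sum_{j\le K'}\mathsf r_j+O\Big(L^2+\eps\sup_{t\le T}|\mathcal N_t|\Big),\\
\frac TL&=\sum_{j\le K'}\mathsf d_j+O\Big(L+\frac1L\sum_{j\le K}\big(1+\big|\log|Z_j+a_{e_j}|\big|\big)\Big).
\end{align*}
Both error terms have expectation $O(L^2)$.

Let $P$ be the transition matrix of the chain, $\bar P$ the Ces\`aro limit of its powers, and $\phi_e=R_e-\Lambda_-D_e$. The rows of $\bar P$ are stationary distributions, so $\bar P\phi\ge0$. Also, $\phi=\bar P\phi+\varphi-P\varphi$ for some function $\varphi$. Hence the partial sums of $\mathsf r_j-\Lambda_-\mathsf d_j$ are bounded below by a martingale minus a constant. The increments of this martingale have bounded second moments, so Doob's inequality gives
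\[
\E\Big(\sum_{j\le K'}(\Lambda_-\mathsf d_j-\mathsf r_j)\Big)_+\le C\sqrt K\le CL^2.
\]
The same bound holds for $\E\big(\sum_{j\le K'}(\mathsf r_j-\Lambda_+\mathsf d_j)\big)_+$. Multiplying by $L/T\le L^{-3}$, we find that $\mathcal G$ contributes at most $C/L$ to \eqref{eq:main}. By \eqref{eq:crude}, its complement contributes at most $CL\,\Pp(\mathcal G^c)+C\eps\le C/L$.

For general $t$, we divide $[0,t]$ into intervals with lengths in $[L^4,2L^4]$, and use the Markov property and the convexity of $\dist(\cdot,I)$. If $t\le\exp(c_U\eps^{-2}/2)$, then by \eqref{eq:crude} and \eqref{eq:stay} the intervals that start outside $U$ make an exponentially small contribution.

\emph{Part (2).} Let $T=L^4$. The Markov property and stationarity give the first inequality below, and subadditivity gives the second:
\[
\int\inf_{|v|=1}\E_z\log|J_Tv|\,\nu(dz)\le T\chi(\nu)\le\int\E_z\log\|J_T\|\,\nu(dz).
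\]
The norm $\|J_T\|$ is at most $\sqrt d$ times the largest norm of a column of $J_T$. It remains to use \eqref{eq:main} for $z\in U$ and \eqref{eq:crude} for $z\notin U$.

\emph{Part (3).} Now $a_e=0$. For $\kappa\in\R$, the variable $Z+\kappa Z'$ has the law of $\sqrt{1+\kappa^2}\,Z$. Therefore
\[
\E\log|1+\kappa Z'/Z|=\E\log|Z+\kappa Z'|-\E\log|Z|=\tfrac12\log(1+\kappa^2).
\]
By the symmetry $(Z,Z')\mapsto(-Z,-Z')$, each sign of $Z$ accounts for half of this expectation. This gives \eqref{eq:Lambda}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:SRB}]
By ellipticity, there is a unique invariant measure $\nu_\eps$, and it has a smooth density. Given $\kappa>0$, choose finitely many closed balls in the basin whose centers are $\kappa$-dense in $\T^d$, and call their union $Q$. The large deviation lower bound \cite[Chapter~5]{FW} gives $\Pp_z\{X_1\in Q\}\ge\exp(-C\kappa^2\eps^{-2})$ for all $z$ and small $\eps$, with $C$ independent of $\kappa$. Hence, for some fixed $t_1\ge t_0$,
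\[
\Pp_z\{X_{t_1}\in U\}\ge\tfrac12\exp(-C\kappa^2\eps^{-2}).
\]
For the stationary process, the events $\{X_0\notin U,X_{t_1}\in U\}$ and $\{X_0\in U,X_{t_1}\notin U\}$ have the same probability. Taking $\kappa$ small and using \eqref{eq:stay}, we obtain $\nu_\eps(U^c)\le\exp(-c\eps^{-2})$. The bounds on $\chi_\eps$ follow from Theorem~\ref{thm:main}.

The remaining claims follow from the theorem of Ledrappier and Young \cite{LY88}. It concerns i.i.d.\ compositions of diffeomorphisms of a compact manifold which, together with their inverses, have log-integrable $C^2$ norms. It states that the entropy of an absolutely continuous ergodic stationary measure is the sum of its positive Lyapunov exponents. It also states that, if the top exponent is positive, the sample measures have absolutely continuous conditional measures on unstable manifolds. The time-one maps of our flow satisfy the integrability condition by \cite{Kif88}.
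\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:split}]
Each $a_e$ is a nonzero multiple of $\varkappa$. The number $R_e$ is continuous in $a_e$ and positive at $a_e=0$, which proves the first claim.

Let $|a_e|\to\infty$, with $s=\sgn a_e$ fixed. On the event $\{|Z|,|Z'|\le|a_e|^{1/2}\}$, we average over the sign of $Z'$. The integrand in $R_e$ becomes
\[
\tfrac12\log\big(1-\tau(e,s)^2\omega_e^2(Z')^2(Z+a_e)^{-2}\big).
\]
By the Cauchy--Schwarz inequality, the complementary event contributes $O(e^{-c|a_e|})$. Hence $a_e^2R_e\to-\tau(e,s)^2\omega_e^2/2$, and $\Lambda_+<0$ for large $|\varkappa|$.
\end{proof}

\section{Approximations}\label{sec:approx}

We first state three local lemmas, whose proofs are in Section~\ref{sec:local}.

\begin{Lemma}\label{lem:first}
The set $\Gamma$ is asymptotically stable. There is $c_1\in(0,1/2)$, independent of $\beta$, such that for $X_0\in U$, w.h.p.\ $X$ visits a departure point with $|y|\le\eps^{c_1}$ before time $2L^2$.
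\end{Lemma}

Let $\alpha_*\in(0,1]$ be the minimum of $\alpha_j$ over all sides and all $j$, with $\alpha_*=1$ if $d\ge3$. Set $c_*=\alpha_*c_1/2$, which does not depend on $\beta$. A departure point is \emph{admissible} if $|y|\le\eps^{c_*}$.

Let $z=(x,y)$ be an admissible point on $e$, let $v$ be a vector at $z$, and write $\gamma=\gamma_e$. From now on, $\lam,\mu,\rho$ refer to the terminal saddle of $e$, and $\rho^-$ is the index of its initial saddle. Let $f$ be a smooth compactly supported function equal to the coordinate $x$ near the terminal saddle. Set $t_+=\beta L$ and
\[
G(t,\cdot)=e^{-\lam t_+}f\circ S^{t_+-t},\qquad F=G(t_-,z),\qquad F'=DG(t_-,z)v.
\]
Thus $F$ measures the displacement of $z$ from the next stable manifold.

We shift time so that the process starts from $(z,v)$ at time $t_-$. Its state at time $t_+$, called the \emph{arrival}, is written as $(x^+,y^+)$, $(u^+,w^+)$ in the coordinates of the terminal saddle. Let
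\[
\hat F=e^{-\lam t_+}x^+,\qquad\hat F'=e^{-\lam t_+}u^+,
\]
and define the Gaussian variables
\[
\xi=\sum_{i=0}^n\int_{t_-}^{t_+}m_i\,dW^i,\qquad\xi'=\sum_{i=0}^n\int_{t_-}^{t_+}\dot m_i\,dW^i.
\]
We identify points and tangent vectors of $\{x=0\}$ with their $y$-components.

\begin{Lemma}\label{lem:connection}
Let $\varrho=|y|+\eps$.
\begin{enumerate}
\item We have $\eps^{C\beta}\le|\psi_e(t_-)|\le Cr^{\rho^-}$, and $|\psi_e(t_-)|\asymp r^{\rho^-}$ if $d=2$. With the notation of \eqref{eq:phase},
\begin{align}
F&=\psi_e(t_-)(0,y)+O(\eps^{-C\beta}|y|^2),\label{eq:F}\\
F'&=\psi_e(t_-)v+O(\eps^{-C\beta}|y||v|),\label{eq:F1}\\
F'&=(\lam+O(\eps^c))\theta F+\psi_e(t_-)(0,w')+O(\eps^{-C\beta}|y||w'|).\label{eq:F2}
\end{align}
\item W.h.p.,
\begin{equation}\label{eq:arrival}
\hat F=F+\eps\xi+O(\eps^{1-C\beta}\varrho),\qquad y^+=\gamma(t_+)+O(\eps^{-C\beta}\varrho).
\end{equation}
\item Let $\bar v_t$ be any solution of the variational equation along $\gamma$ that is tangent to the stable manifold of the terminal saddle. Set
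\[
\Delta=\varrho|v|+|v-\bar v_{t_-}|,\qquad
\zeta=\sum_{i=0}^n\int_{t_-}^{t_+}e^{-\lam t}DM_i(\gamma(t))\bar v_t\,dW^i_t.
\]
Then w.h.p.,
\begin{equation}\label{eq:arrivalv}
\hat F'=F'+\eps\zeta+O(\eps^{1-C\beta}\Delta),\qquad w^+=\bar v_{t_+}+O(\eps^{-C\beta}\Delta).
\end{equation}
If $\bar v=\theta\dot\gamma$, then $\zeta=\theta(\lam\xi+\xi')$.
\end{enumerate}
\end{Lemma}

After the arrival, the noise hardly affects the unstable coordinate.

\begin{Lemma}\label{lem:saddle}
Fix $c_0\in(0,1)$. Suppose that $X_0=(x_0,y_0)$ in the coordinates of a saddle, where $\eps^{1-c_0}\le|x_0|\le r$ and $|y_0|\le\eps^{c_0}$. Let $t_*=\lam^{-1}\log(r/|x_0|)$. Then w.h.p., at time $t=t_*$,
\begin{equation}\label{eq:saddle}
x_t=e^{\lam t}x_0(1+O(\eps^c)),\qquad y_t=e^{A_0t}y_0+O\big(\eps^ce^{-\mu t}|y_0|+\eps L^{3/4}\big).
\end{equation}
Suppose also that $v=(u_0,w_0)\neq0$ satisfies $|w_0|\le\eps^{c_0}|p|$, where $p=u_0/x_0$. Then w.h.p., at the same time, $J_tv=(u_t,w_t)$ satisfies
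\begin{equation}\label{eq:saddlev}
\begin{split}
u_t&=e^{\lam t}u_0(1+O(\eps^c)),\\
w_t&=e^{A_0t}w_0+O\big(\eps^ce^{-\mu t}(|w_0|+|p||y_0|)+\eps^{1+c}|p|\big).
\end{split}
\end{equation}
\end{Lemma}

We will repeatedly use the following elementary bound. It holds for every Gaussian variable $Y$ with $\E Y^2>0$, centered or not, with an absolute constant:
\begin{equation}\label{eq:anti}
\Pp\{|Y|\le\kappa(\E Y^2)^{1/2}\}\le C\kappa,\qquad\kappa>0.
\end{equation}

\subsection{Proof of Lemma~\ref{lem:entrance}}\label{sec:position}

We first describe one \emph{step}: the motion from an admissible point to the arrival, followed by the passage of Lemma~\ref{lem:saddle}. The length of each of these two stages is determined at its beginning, so steps end at stopping times. A sequence of steps is terminated at the end of the first stage in which an asserted estimate fails.

By \eqref{eq:F}, we have $|F|\le Cr^{\rho^-}|y|\le|y|$. The mean of $\xi$ is bounded, and its variance tends to $\|m\|^2>0$. So \eqref{eq:arrival} and \eqref{eq:anti} give, w.h.p.,
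\begin{equation}\label{eq:hatF}
|\hat F-F|\le\eps L,\qquad|\hat F|\ge\eps L^{-5}.
\end{equation}
By \eqref{eq:chart}, $\eps^{C\beta}\le|\gamma(t_+)|\le Ce^{-\mu t_+}$, and $|\gamma(t_+)|\asymp e^{-\mu t_+}$ if $d=2$. Thus $y^+$ equals $\gamma(t_+)$ up to a relative error $O(\eps^c)$. Since $x^+=\eps^{-\lam\beta}\hat F$, Lemma~\ref{lem:saddle} applies at the arrival, and
\begin{equation}\label{eq:tstar}
t_++t_*=\lam^{-1}\log(r/|\hat F|).
\end{equation}

The step therefore ends near the connection selected by $\sgn\hat F$, at a point with $|x^\new|=r(1+O(\eps^c))$ and
\begin{equation}\label{eq:ynew}
|y^\new|\le C(|\hat F|/r)^\rho+\eps L.
\end{equation}
Suppose that this point is admissible. By \eqref{eq:tminus} and \eqref{eq:tstar}, the duration of the step is
\begin{equation}\label{eq:duration}
\lam^{-1}\log(1/|\hat F|)+t_-^\new-t_-+O(1).
\end{equation}
By \eqref{eq:F} and \eqref{eq:saddle}, the new displacement is
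\begin{equation}\label{eq:Fnew}
F^\new=\kappa|\hat F|^\rho+O(\eps^{1+c}),\qquad|\kappa|\le C.
\end{equation}
If $d=2$, then also $|\kappa|\ge c$. Moreover, $e^{-\mu t_*}y^+$ then has the sign of $\gamma(t_+)$, so the sign of $\kappa$ is that of the side following $(e,\sgn\hat F)$.

Next we follow a run from an admissible point with $|F|\le\eps L^2$, numbering the steps by $j=1,2,\dots$. By \eqref{eq:hatF}, $\eps L^{-5}\le|\hat F_1|\le2\eps L^2$. Let $k$ and $\alpha_j$ correspond to the side $(e,\sgn\hat F_1)$. By (A), we have $\alpha_*\le\alpha_j<1$ for $2\le j\le k$. Induction using \eqref{eq:hatF}, \eqref{eq:ynew} and \eqref{eq:Fnew} shows that w.h.p.\ the first $k$ steps follow the run of this side, and
\begin{equation}\label{eq:inrun}
|\hat F_j|\asymp|\hat F_1|^{\alpha_j}\quad(1\le j\le k),\qquad
\eps^{1-c}\le|F_j|\le|y_j|\le\eps^{c_*}\quad(2\le j\le k).
\end{equation}
In the last step, since $\alpha_{k+1}>1$,
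\begin{equation}\label{eq:last}
e^{-\mu_kt_*}=\eps^{-\mu_k\beta}(|\hat F_k|/r)^{\rho_k}\le\eps^{\alpha_{k+1}-C\beta}\le\eps.
\end{equation}
By \eqref{eq:saddle}, the run ends at a fresh point on $\nx(e,\sgn\hat F_1)$.

It remains to reach an admissible point with $|F|\le\eps L^2$. Start from the point given by Lemma~\ref{lem:first}, where $|F_1|\le\eps^{c_1}$. As long as the displacements exceed $\eps L^2$, \eqref{eq:hatF} and \eqref{eq:Fnew} show that $|F_{j+1}|\le C|F_j|^{\rho_j}$. If $d=2$, they also show that the steps follow the boundary of a cell. The products $\rho_1\cdots\rho_j$ are then at least $\alpha_*$, so all the points are admissible by \eqref{eq:ynew}. By (A) these products tend to infinity, so $|F_j|\le\eps L^2$ after a bounded number of steps. Each step takes time $O(L)$, and the lemma follows.\qed

\subsection{Proof of Lemma~\ref{lem:run}}

At a fresh point, \eqref{eq:F} gives $F=O(\eps^{1+c})$. We follow the run constructed above and let $\varsigma$ be the time at which it ends. The variables $\xi,\xi'$ will refer to its first step.

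We have $\int_\R\langle m,\dot m\rangle dt=0$ and $\int_\R\dot m_0\,dt=0$. All these functions decay exponentially, and $|t_\pm|\ge cL$. Hence, up to $O(\eps^c)$, the vector $(\xi,\xi')$ has mean $(\|m\|a_e,0)$ and covariance $\operatorname{diag}(\|m\|^2,\|\dot m\|^2)$. Standardizing it, we obtain a standard Gaussian vector $(Z,Z')$ such that w.h.p.
\begin{equation}\label{eq:ZZ}
\xi=\|m\|(Z+a_e)+O(\eps^c),\qquad\xi'=\|\dot m\|Z'+O(\eps^c).
\end{equation}
Also, w.h.p.,
\begin{equation}\label{eq:xi}
L^{-5}\le|\xi|\le L,\qquad|\xi'|\le L,\qquad\hat F_1=\eps\xi(1+O(\eps^c)).
\end{equation}
This proves the assertion about $X_\varsigma$ in part (1). Part (2) follows by summing \eqref{eq:duration} and using \eqref{eq:inrun}.

We turn to the tangent vector. Let $(u_j^+,w_j^+)$ be its value at the $j$th arrival, and let
\[
p_j=u_j^+/x_j^+=\hat F_j'/\hat F_j,\qquad h=F'_1/\eps.
\]
It suffices for part (1) to prove that
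\begin{equation}\label{eq:goal}
|w_k^+|\le\eps^c|p_k|.
\end{equation}
Indeed, \eqref{eq:saddlev} and \eqref{eq:last} then show that the $w$-component of $J_\varsigma v$ is $O(\eps|p_k|)$, and that
\begin{equation}\label{eq:finalphase}
\theta(J_\varsigma v)=\lam_k^{-1}p_k(1+O(\eps^c)).
\end{equation}

\smallskip\noindent\emph{Case 1: $d=2$ or $v$ is aligned.} Let $\theta=\theta(v)$ and $N=|\theta|+|h|$. If $v$ is aligned, then $|w'|\le C\eps L^2|\theta|$, and \eqref{eq:F2} gives
\begin{equation}\label{eq:hsmall}
h=O(\eps^c|\theta|).
\end{equation}
If $d=2$, we can solve \eqref{eq:F2} for $w'$. In either situation $|w'|\le\eps^{1-C\beta}N$, and in particular $N>0$.

We apply Lemma~\ref{lem:connection} with $\bar v=\theta\dot\gamma$, for which $\Delta\le\eps^{1-C\beta}N$. By \eqref{eq:arrivalv} and \eqref{eq:xi},
\begin{equation}\label{eq:p1}
p_1=\lam_1\theta+\eta+O(\eps^cN),\qquad|w_1^+|\le\eps^cN,\qquad\text{where }\eta=\frac{h+\theta\xi'}\xi.
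\end{equation}
Define
\[
\tau_j=\sum_{i=1}^j\alpha_i/\lam_i,\qquad\theta_j=\theta+\tau_j\eta,\qquad0\le j\le k.
\]
For $j\ge1$, the variable $\xi\theta_j=\theta(\xi+\tau_j\xi')+\tau_jh$ is Gaussian. Its variance is at least $c\theta^2$ and its mean is $\tau_jh+O(|\theta|)$, so its second moment is at least $cN^2$. By \eqref{eq:anti} and \eqref{eq:xi}, w.h.p.
\begin{equation}\label{eq:nocancel}
L^{-6}N\le|\theta_j|\le CL^6N,\qquad1\le j\le k.
\end{equation}

We claim that w.h.p., for $1\le j\le k$,
\begin{equation}\label{eq:claim}
p_j=\lam_j\theta_j+O(\eps^cN),\qquad|w_j^+|\le\eps^cN.
\end{equation}
For $j=1$ this is \eqref{eq:p1}, which settles the claim if $d\ge3$. For $d=2$ we prove it by induction, together with
\begin{equation}\label{eq:claim2}
w_j^+/y_j^+=-\mu_j\theta_{j-1}+O(\eps^cN).
\end{equation}
For $j=1$, \eqref{eq:claim2} follows from \eqref{eq:arrival}, \eqref{eq:arrivalv} and $\dot\gamma(t_+)/\gamma(t_+)=-\mu_1+O(\eps^c)$.

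Suppose that both statements hold for some $j<k$. By \eqref{eq:nocancel} and \eqref{eq:claim}, the second part of Lemma~\ref{lem:saddle} applies at $O_j$. By \eqref{eq:inrun}, the passage ends with $|y|\ge\eps^{1-c}$. Therefore \eqref{eq:saddle} and \eqref{eq:saddlev} show that it preserves both ratios $u/x$ and $w/y$ up to $O(\eps^cN)$. At the next departure point the phase is thus $\tilde\theta=\theta_j+O(\eps^cN)$, and
\[
w'/y=\mu_j(\theta_j-\theta_{j-1})+O(\eps^cN)=\alpha_{j+1}\eta+O(\eps^cN).
\]
By \eqref{eq:F} and \eqref{eq:F2},
\[
F'_{j+1}/F_{j+1}=\lam_{j+1}\theta_j+\alpha_{j+1}\eta+O(\eps^cN)=\lam_{j+1}\theta_{j+1}+O(\eps^cN).
\]

Now apply Lemma~\ref{lem:connection} on the next connection with $\bar v=\tilde\theta\dot\gamma$, so that $\Delta\le\eps^{c_*-C\beta}N$. W.h.p., the noise changes $F_{j+1}$ by $O(\eps L)$ and $F'_{j+1}$ by $O(\eps L^7N)$. Since $|F_{j+1}|\ge\eps^{1-c}$, their ratio changes by $O(\eps^cN)$. This gives the formula for $p_{j+1}$. The second relations in \eqref{eq:arrival} and \eqref{eq:arrivalv} give \eqref{eq:claim2} for $j+1$, and hence $|w^+_{j+1}|\le\eps^cN$. The induction is complete.

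Estimates \eqref{eq:nocancel} and \eqref{eq:claim} imply \eqref{eq:goal}. By \eqref{eq:finalphase}, they also give $\theta(J_\varsigma v)=\theta_k(1+O(\eps^c))$. If $v$ is aligned, then by \eqref{eq:ZZ}, \eqref{eq:xi} and \eqref{eq:hsmall},
\[
\theta_k=\theta\Big(1+\frac{\tau(e,s)\omega_eZ'}{Z+a_e}\Big)+O(\eps^c|\theta|).
\]
In view of \eqref{eq:nocancel}, this proves part (3).

\smallskip\noindent\emph{Case 2: $d\ge3$ and $v$ is arbitrary.} Here $k=1$, and only \eqref{eq:goal} remains to be proved. Let $\bar v_{t_-}$ be the orthogonal projection of $v$ onto the kernel of $\psi_e(t_-)$. Let $\bar v_t$ and $\zeta$ be the corresponding objects of Lemma~\ref{lem:connection}, and set
\[
N=\big(\E(h+\zeta)^2\big)^{1/2}.
\]
By (B) and compactness of the unit sphere, some fixed bounded time interval already contributes at least $c|\bar v_0|^2$ to the variance of $\zeta$. Hence $|\bar v_0|\le CN$. It follows that $|\bar v_{t_-}|$ and $(\E\zeta^2)^{1/2}$ are at most $\eps^{-C\beta}N$, and therefore so is $|h|$.

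By \eqref{eq:F1} and the lower bound on $|\psi_e(t_-)|$,
\[
|v-\bar v_{t_-}|\le\eps^{1-C\beta}(N+|v|).
\]
Consequently $|v|\le\eps^{-C\beta}N$, so that $N>0$ and $\Delta\le\eps^{1-C\beta}N$. Now \eqref{eq:arrivalv}, \eqref{eq:anti} and \eqref{eq:xi} give, w.h.p.,
\[
|p_1|\ge cL^{-6}N,\qquad|w_1^+|\le Ce^{-\mu_1t_+}|\bar v_0|+\eps^{1-C\beta}N\le\eps^cN.
\]
This proves \eqref{eq:goal}.\qed

\section{Local estimates}\label{sec:local}

Stochastic integrals are estimated as follows. Suppose that an adapted process $H$ satisfies $|H_t|\le\bar H$ on $[j,j+1]$, with $\bar H$ deterministic. By the exponential martingale inequality,
\begin{equation}\label{eq:mart}
\Pp\Big\{\sup_{j\le t\le j+1}\Big|\int_j^tH\,dW^i\Big|>L^{3/4}\bar H\Big\}\le C\exp(-cL^{3/2}).
\end{equation}
So the corresponding bound holds w.h.p.\ simultaneously on $O(L^2)$ unit intervals. When $H$ is only bounded up to a stopping time, we apply this to the stopped integral.

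\subsection{Coordinates near a saddle}\label{sec:coord}

Straightening the stable and unstable manifolds gives $b=(g_0(x,y)x,A(x,y)y)$ with smooth $g_0$ and $A$. A linear change of $y$ gives the inequality in \eqref{eq:chart}. On the local stable manifold, the flow and all its derivatives decay exponentially, so the function
\[
\phi(y)=\int_0^\infty\big(g_0(S^t(0,y))-\lam\big)dt
\]
is smooth. Replacing $x$ by $xe^{\phi(y)}$ gives $g(0,y)=\lam$. We normalize $x$ so that $Dx(O)=\ell$.

On $\{x=0\}$, the variational equation reads $\dot u=\lam u$ in its first component, and $\|DS^t\|\le Ce^{\lam t}$. Hence the limit defining $\psi$ exists there and equals $Dx$. It extends to all of $W^s(O)$ through the identity
\begin{equation}\label{eq:equiv}
\psi(S^tz)DS^t(z)=e^{\lam t}\psi(z).
\end{equation}

It follows that $\psi_e$ solves $\dot\psi_e=-\psi_eDb(\gamma_e)$, annihilates $\dot\gamma_e$, and is $O(e^{-\lam t})$ as $t\to\infty$. Near the initial saddle of $e$ it therefore has the form $(0,\tilde\psi)$, where $\frac d{dt}\tilde\psi=-\tilde\psi A(\gamma_e(t))$. The difference $A(\gamma_e(t))-A_0$ is integrable at $-\infty$. With $\mu^-$ denoting the contraction rate at that saddle, we obtain
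\begin{equation}\label{eq:psidecay}
ce^{-C|t|}\le|\psi_e(t)|\le Ce^{-\mu^-|t|},\qquad t\le0,
\end{equation}
and $|\psi_e(t)|\asymp e^{-\mu^-|t|}$ if $d=2$.

\subsection{Proof of Lemma~\ref{lem:connection}}

The interval $[t_-,t_+]$ has length at most $C\beta L$, with $C$ independent of $\beta$. On this interval, the spatial derivatives of $G$ up to order four are therefore bounded by $\eps^{-C\beta}$. By \eqref{eq:equiv}, for $z'$ in a neighborhood of $\gamma(t)$ within the stable manifold,
\begin{equation}\label{eq:DG}
G(t,z')=0,\qquad DG(t,z')=e^{-\lam t}\psi(z').
\end{equation}

The bounds on $\psi_e(t_-)$ follow from \eqref{eq:psidecay} and \eqref{eq:tminus}. Taylor expansion at $\gamma(t_-)=(x,0)$ gives \eqref{eq:F} and \eqref{eq:F1}. The point $z'=S^{t_+-t_-}z$ is within $\eps^c$ of the terminal saddle. Since the flow preserves $b$,
\[
DG(t_-,z)b(z)=e^{-\lam t_+}Df(z')b(z')=g(z')F=(\lam+O(\eps^c))F.
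\]
Combining this with \eqref{eq:F1} for the vector $(0,w')$, we obtain \eqref{eq:F2}.

Let $v_t$ be the tangent process, which solves
\[
dv_t=Db(X_t)v_tdt+\eps\sum_{i=0}^nD\sigma_i(X_t)v_t\,dW^i_t.
\]
By \eqref{eq:crude}, \eqref{eq:mart} and Gronwall's inequality, w.h.p.\ on $[t_-,t_+]$ we have, in turn,
\begin{equation}\label{eq:gronwall}
|v_t|\le\eps^{-C\beta}|v|,\qquad|X_t-\gamma(t)|\le\eps^{-C\beta}\varrho,\qquad|v_t-\bar v_t|\le\eps^{-C\beta}\Delta.
\end{equation}

Set $G_i=DG\,\sigma_i$ and $G_*=\frac12\sum_{i\ge1}D^2G[\sigma_i,\sigma_i]$. Since $\partial_tG+DG\,b=0$, It\^o's formula gives
\begin{align*}
d\,G(t,X_t)&=\eps\sum_{i=0}^nG_i(t,X_t)\,dW^i_t+\eps^2G_*(t,X_t)dt,\\
d\big(DG(t,X_t)v_t\big)&=\eps\sum_{i=0}^nDG_i(t,X_t)v_t\,dW^i_t+\eps^2DG_*(t,X_t)v_t\,dt.
\end{align*}
On the event \eqref{eq:gronwall}, the left sides integrate to $\hat F-F$ and $\hat F'-F'$. The terms with $\eps^2$ are within the stated errors, because $\varrho\ge\eps$ and $\Delta\ge\eps|v|$.

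In the other terms we replace $(X_t,v_t)$ by $(\gamma(t),\bar v_t)$. By \eqref{eq:gronwall} and \eqref{eq:mart}, this costs $O(\eps^{1-C\beta}\varrho)$ in the first line and $O(\eps^{1-C\beta}\Delta)$ in the second. Since $\bar v_t$ is tangent to the stable manifold, \eqref{eq:DG} gives
\[
G_i(t,\gamma(t))=m_i(t),\qquad DG_i(t,\gamma(t))\bar v_t=e^{-\lam t}DM_i(\gamma(t))\bar v_t.
\]
This proves the first relations in \eqref{eq:arrival} and \eqref{eq:arrivalv}. The second ones follow from \eqref{eq:gronwall} at $t=t_+$. Finally, $M_i(\gamma(t))=e^{\lam t}m_i(t)$, so
\[
e^{-\lam t}DM_i(\gamma(t))\dot\gamma(t)=\lam m_i(t)+\dot m_i(t).
\]
This is the formula for $\zeta$ when $\bar v=\theta\dot\gamma$.\qed

\subsection{Proof of Lemma~\ref{lem:saddle}}

Define the deterministic envelopes
\[
\bar x_t=e^{\lam t}|x_0|,\quad\bar y_t=e^{-\mu t}|y_0|+\eps L,\quad
\bar u_t=|p|\bar x_t,\quad\bar w_t=e^{-\mu t}|w_0|+|p|\bar y_t.
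\]
We stop at time $t_*\le CL$, or earlier if one of $|x_t|,|y_t|,|u_t|,|w_t|$ reaches twice its envelope. For \eqref{eq:saddle} alone, the last two components are omitted throughout. Before stopping,
\[
|x_t|+|y_t|\le\eps^c,\qquad\bar u_t\le r|p|,\qquad\bar w_t\le\eps^c|p|.
\]
The envelopes change by bounded factors on unit intervals. For $s\le t$, they satisfy $e^{-\mu(t-s)}\bar y_s\le\bar y_t$ and $e^{-\mu(t-s)}\bar w_s\le\bar w_t$.

By \eqref{eq:chart}, the contributions of $b$ to the drifts of $x,y,u,w$ are, respectively,
\begin{gather*}
\lam x+O(\eps^c\bar x),\qquad A_0y+O(\eps^c\bar y),\\
\lam u+O(\eps^c\bar u+\bar x\bar w),\qquad A_0w+O(\eps^c\bar w+\bar y\bar u).
\end{gather*}
Here $\bar x\bar w\le\eps^c\bar u$ and $\bar y\bar u\le r\bar w$.

The remaining drift and diffusion coefficients are $O(\eps)$ in the equations for $x,y$, and $O(\eps(\bar u+\bar w))$ in those for $u,w$. They are controlled by
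\[
\eps\le\eps^{c_0}\bar x,\qquad\eps\bar w\le\eps|p|\le\eps^{c_0}\bar u,\qquad\eps\bar u\le\eps r|p|\le r\bar w.
\]
Thus each equation is the linear one, with coefficient $\lam$ or $A_0$, plus terms whose coefficients are $O(\eps^c)$ times its own envelope. The only exception is the $O(\eps)$ terms in the equation for $y$.

We apply Duhamel's formula, use $\|e^{A_0t}\|\le e^{-\mu t}$, and estimate the stochastic integrals on unit intervals by \eqref{eq:mart}. W.h.p., each component differs from the solution of its linear equation by at most $CL^2\eps^c$ times its envelope. For $y$ there is an additional error of at most
\[
C\eps L^{3/4}\sum_{j\ge0}e^{-\mu j}\le C\eps L^{3/4}.
\]
For small $\eps$, these bounds keep all components strictly below twice their envelopes. Hence the process is not stopped before $t_*$, and \eqref{eq:saddle} and \eqref{eq:saddlev} follow.\qed

\subsection{Proof of Lemma~\ref{lem:first}}

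We begin with the deterministic flow. Given a small $\kappa>0$, surround each saddle by a box $\{|x|,|y|\le\delta\}$ in which $|g-\lam|\le\kappa$ and $\langle y,Ay\rangle\le-(\mu-\kappa)|y|^2$. Let $T_1,T_2,\dots$ be the successive times that an orbit spends in the boxes. The sequence ends if one of them is infinite.

The orbit leaves the $j$th box with $|y|\le\delta e^{-(\mu_j-\kappa)T_j}$. If it is then close to $\Gamma$, it enters the next box after a bounded time, with $|x|\le Ce^{-(\mu_j-\kappa)T_j}$. Hence
\[
(\lam_{j+1}+\kappa)T_{j+1}\ge(\mu_j-\kappa)T_j-C.
\]
If $d=2$, the orbit follows the boundary of a cell. By (A), for small $\kappa$ there is $q>1$ such that, once some $T_{j_0}$ is large enough, $T_{j+i}\ge cq^iT_j$ for all $j\ge j_0$ and $i\ge0$. An orbit that starts close to $\Gamma$ has a large $T_1$ or $T_2$. This proves asymptotic stability.

The geometric growth also shows that, for $z\in U$, every interval $[0,t]$ contains a subinterval of length at least $ct-C$ which the orbit of $z$ spends in one box. At the midpoint of that subinterval, $|x|+|y|\le Ce^{-ct}$. Take $t=c'L$ with $c'$ small. By Gronwall's inequality and \eqref{eq:mart}, w.h.p.\ $X$ stays within $\eps^{1/2}$ of this orbit up to time $t$. So w.h.p., at a deterministic time not exceeding $c'L$, we have $|x|+|y|\le\eps^{2c_1}$ near some saddle. Here $c_1\in(0,1/4)$ does not depend on $\beta$, and we take $\beta<c_1$.

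We restart the process at that time and consider its exit from $Q=\{|x|,|y|<r\}$. Let $\tilde x=x+\eps M_0(O)/\lam$. In $Q$, this process has drift $g\tilde x+O(\eps r)$. Its quadratic variation has rate $\eps^2\mathsf a$, where $c\le\mathsf a\le C$ by (B). Let $V=\frac12\log(\tilde x^2+B\eps^2)$, with $B$ a constant, and $\mathsf x=\tilde x/\eps$. The drift of $V$ is
\[
\frac{g\mathsf x^2}{\mathsf x^2+B}+\frac{\mathsf a}2\,\frac{B-\mathsf x^2}{(\mathsf x^2+B)^2}+O(r).
\]
For $\mathsf x^2\le B/2$, the second term is at least $\mathsf a/(9B)$. For $\mathsf x^2\ge B/2$, the first term is at least $g/3$ and the second is at least $-\mathsf a/(2B)$. So for large $B$ and small $\eps$, the drift is at least $c>0$.

The oscillation of $V$ on $Q$ is $O(L)$, so the mean exit time from every point of $Q$ is at most $CL$. By the Markov property, the exit time exceeds $L^2$ with probability at most $e^{-cL}$.

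Up to the minimum of the exit time and $L^2$, Duhamel's formula and \eqref{eq:mart} give, w.h.p.,
\[
\sup|y_t|\le\eps^{2c_1}+Cr\sup|y_t|+C\eps L^{3/4}.
\]
Hence $|y_t|\le\eps^{c_1}<r$ throughout. The process therefore leaves $Q$ through $\{|x|=r\}$, at a departure point with $|y|\le\eps^{c_1}$.\qed

\end{document}
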